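# Newton polygons and bigness of the cotangent bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety in characteristic $p$. We prove that $\Omega^1_X$ is big if some Newton stratum of a convergent $F$-isocrystal on $X$ has an isolated point. It follows that a smooth projective variety over a finite field with a large semisimple $\ell$-adic local system has big cotangent bundle. For the local system of an abelian scheme, generic largeness suffices. There is no restriction on $p$, on the rank, or on the liftability of $X$.

**Contents.** 1. Introduction. 2. Preliminaries on $F$-isocrystals. 3. Determinants of lattices. 4. Initial forms of horizontal sections. 5. Bigness of the cotangent bundle.

## 1. Introduction

Brunebarbe–Klingler–Totaro proved in [BKT, Section 3] that a compact Kähler manifold has big cotangent bundle if it carries a complex variation of Hodge structure whose period map is immersive at one point. Their proof uses the curvature of period domains. In this paper we prove counterparts of this theorem in characteristic $p$, where the Newton stratification takes the place of the period map.

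As in [BKT], a vector bundle is *big* if $\mathcal O(1)$ is big on its projective bundle of hyperplanes.

### 1.1. Large local systems

Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $p$, and let $\ell\neq p$. Following Kollár [Kol], an $\ell$-adic local system on $X$ is *large* if it has infinite monodromy on the normalization of every closed integral curve in $X$. It is *generically large* if this holds for every closed integral curve $C\subset X_{k'}$ with dense image in $X$, where $k'/k$ is any algebraically closed extension.

**Theorem 1.1.1.** *Let $X_0$ be a smooth projective geometrically connected variety over a finite field, with base change $X$ to $\overline{\mathbb F}_p$. Assume that some semisimple lisse $\overline{\mathbb Q}_\ell$-sheaf on $X_0$ is large on $X$. Let $Y$ be a smooth projective variety of positive dimension with a morphism $Y\to X$ which is generically finite onto its image. Then $\Omega^1_Y$ is big.*

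**Theorem 1.1.2.** *Let $X$ be a smooth projective variety of positive dimension over $k$. If there is an abelian scheme over $X$ whose rational $\ell$-adic Tate module is generically large, then $\Omega^1_X$ is big.*

**Remark 1.1.3.** Semisimplicity is needed in Theorem 1.1.1, since an abelian variety has a large unipotent local system. In Theorem 1.1.2 it would not be enough to assume that the map to the moduli space is finite, because of Moret-Bailly's families over $\mathbb P^1$ [MB].

### 1.2. $F$-isocrystals

A convergent $F$-isocrystal on $X$ has a Newton polygon at each point. The loci on which this polygon is constant are the *Newton strata*. Our main result has a hypothesis at a single point.

**Theorem 1.2.1.** *Let $X$ be a smooth projective variety of positive dimension over $k$, and let $\mathcal E$ be a convergent $F$-isocrystal on $X$. If some Newton stratum of $\mathcal E$ has an isolated point, then $\Omega^1_X$ is big.*

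Let $D$ be the divisorial part of the complement of the open Newton stratum. The proof has two parts.

First we show that $D$ is big (Theorem 3.3.2). To a lattice in $\mathcal E$ over the perfection of an alteration of $X$, we attach a $\mathbb Q$-line bundle, using the determinant of Bhatt–Scholze [BS]. This bundle is nef for *every* lattice. Modifying the lattice along a vector of maximal slope then gives a lower bound for its top self-intersection number.

Second we construct a nonzero section of $\operatorname{Sym}^m\Omega^1_X(-D)$ (Theorem 4.3.1). We extend a vector of maximal slope horizontally over the generic residue disc and take its initial forms for Gauss valuations. Frobenius acts on these forms by taking $p$-th powers, so a uniform bound on their poles forces regularity. A comparison with the residue disc at the generic point of a component of $D$ gives the vanishing.

**Remark 1.2.2.** Theorem 1.1.1 uses the crystalline companions constructed in Kedlaya's preprint [Ke2]. The other results do not. We do not prove that "large" can be weakened to "generically large" in Theorem 1.1.1.

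### 1.3. Motivation

Over $\mathbb C$, Zuo [Zuo] proved weak positivity of the cotangent bundle in the presence of a generically immersive period map, and [BKT] obtained bigness.

In characteristic $p$, the closest results known to us say that Newton polygons cannot jump when $\Omega^1_X$ has no positivity. Tsuzuki [Tsu] and D'Addezio [DA] proved this for abelian varieties. More recently, [Hyp, Theorem C] proved it whenever $\mu_{\max}(\Omega^1_X)\le0$. Under the hypothesis of Theorem 1.2.1, that result gives a subsheaf of $\Omega^1_X$ of positive slope. Bigness says that $h^0(X,\operatorname{Sym}^m\Omega^1_X)$ has the largest possible order of growth.

Several ideas in the proof have antecedents. Positivity of Hodge bundles has been related to sections on strata by Oort [Oo] and Goldring–Koskivirta [GK]. Goldring [Gol] proved nefness of the Griffiths bundle of a $G$-zip under a condition on $p$. The integrality of vectors of maximal slope is close to the reverse filtration of de Jong [dJ]. The relation between slopes and the growth of horizontal sections goes back to Dwork; see Chiarellotto–Tsuzuki [CT].

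### 1.4. Outline of this paper

Section 2 collects the facts on $F$-isocrystals that we need. Sections 3 and 4 carry out the two parts of the proof and are independent of each other. Section 5 proves the three theorems above.

### Notation

The field $k$ is algebraically closed of characteristic $p$, and $W=W(k)$. Varieties are integral. An alteration is a projective, surjective, generically finite morphism of varieties; it may be inseparable. We write $\sigma$ for the Frobenius of Witt vectors, $[\,\cdot\,]$ for the Teichmüller lift, and $v_p$ for the $p$-adic valuation. For $x=\sum[x_i]p^i$, we call the $x_i$ the *digits* of $x$.

## 2. Preliminaries on $F$-isocrystals

In Sections 2–4, $X$ is a smooth projective variety of dimension $n\ge1$ over $k$, with function field $K$, and $\mathcal E$ is a convergent $F$-isocrystal on $X$. General references are [Ber] and [Ke1].

### 2.1. Values and horizontal sections

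Let $T$ be a $p$-complete, $p$-torsion free $W$-algebra with a morphism from $\operatorname{Spec}T/p$ to an affine open of $X$. Since $\mathcal E$ comes from a crystal [Ber, Théorème 2.4.2], it has a value $\mathcal E(T)$. This is a finite projective $T[1/p]$-module, compatible with base change. A Frobenius lift on $T$ gives a semilinear map $F$ on $\mathcal E(T)$ whose linearization is bijective.

For a perfect domain $R$ with fraction field $R'$, we will often use the equality
$$W(R)[1/p]\cap W(R')=W(R).\tag{2.1}$$

A *chart* is an affine open $\operatorname{Spec}A\subset X$ with étale coordinates $t_1,\dots,t_n$. We let $\widetilde A$ be its $p$-complete lift, formally étale over $W\langle t_1,\dots,t_n\rangle$, with the Frobenius lift $\phi(t_i)=t_i^p$.

Let $x\colon A\to R$ be a $k$-algebra map to a perfect domain. It lifts uniquely to
$$\theta_x\colon\widetilde A\to W(R)[[\tau_1,\dots,\tau_n]],\qquad t_i\mapsto[x(t_i)]+\tau_i .$$
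Let $\mathcal R_R$ be the ring of series $\sum a_J\tau^J$ over $W(R)[1/p]$ such that $v_p(a_J)+\rho|J|\to\infty$ for every $\rho>0$. The maps $\sigma$ and $t_i\mapsto t_i^p$ define an endomorphism $\phi$ of $\mathcal R_R$ preserving the ideal $(\tau)$.

The Taylor series of the connection on $\mathcal E(\widetilde A)$ converges on the open unit polydisc. Hence each $s\in\mathcal E(W(R))$ is the value at $\tau=0$ of a unique horizontal section
$$y(s)\in\mathcal E(\widetilde A)\otimes_{\theta_x}\mathcal R_R .$$
These sections give an isomorphism $\mathcal E(W(R))\otimes\mathcal R_R\simeq\mathcal E(\widetilde A)\otimes\mathcal R_R$. By uniqueness, $F(y(s))=y(Fs)$.

### 2.2. Newton strata

We use the following results; see [Kat] and [Ke1, Sections 3 and 4].

* **Semicontinuity.** For every $r$, the sum of the $r$ largest slopes can only decrease under specialization, and the sum of all slopes is constant. On each subvariety, the generic polygon is attained on an open set.
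* **Slope filtration.** On a smooth variety where the Newton polygon is constant, an $F$-isocrystal has a unique filtration with isoclinic quotients of increasing slopes.

By semicontinuity, a direct sum has constant polygon only if each summand does. Also, if the polygon of $\mathcal E$ changes under a specialization, then the largest slope of some $\bigwedge^r\mathcal E$ strictly decreases.

We write $U\subset X$ for the open Newton stratum.

**Definition 2.2.1.** A *Newton flag* on a closed subvariety $Z\subset X$ of dimension $m$ is a chain of closed subvarieties
$$Z=Z_m\supset Z_{m-1}\supset\dots\supset Z_0,\qquad\dim Z_i=i,$$
such that the Newton polygons at the generic points of $Z_i$ and $Z_{i-1}$ differ for each $i$.

**Lemma 2.2.2.**

1. *If a closed point $x$ is isolated in its Newton stratum, then $X$ has a Newton flag.*
2. *If the Newton polygon is nonconstant on every closed curve in $X$, then every closed subvariety has a Newton flag.*
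3. *Let $Y\to Z$ be an alteration with $Y$ smooth. If $Z$ has a Newton flag, then so does $Y$, for the pullback of $\mathcal E$.*

*Proof.* Let $Z$ be a closed subvariety of positive dimension. Let $Z^{\mathrm{jump}}$ be the closed subset where the polygon differs from the generic polygon of $Z$.

(1) If $x\in Z$, then $x\in Z^{\mathrm{jump}}$. By induction, it suffices to show that $Z^{\mathrm{jump}}$ has pure codimension one near $x$. This is the purity theorem of de Jong–Oort [dJO]. We deduce it from the following form [Vas, Main Theorem B]: the Newton strata of an $F$-crystal over a reduced $\mathbb F_p$-scheme are affine over that scheme.

Take a chart containing $x$. As $\widetilde A$ is regular, $\mathcal E(\widetilde A)$ is stably free after shrinking the chart. After adding trivial summands and multiplying $F$ by a power of $p$, it has a basis in which $F$ has entries in $\widetilde A$. This gives an $F$-crystal on the perfection of $Z\cap\operatorname{Spec}A$ with the same strata. Its open stratum is affine, so the complement has pure codimension one.

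(2) If $Z^{\mathrm{jump}}$ had no component of codimension one, a general complete intersection curve in $Z$ would avoid it. The assertion follows by induction.

(3) Put $Y_m=Y$. Choose $Y_{i-1}$ to be a component of the preimage of $Z_{i-1}$ in $Y_i$ which maps onto $Z_{i-1}$. It has dimension $i-1$. ∎

### 2.3. Vectors of maximal slope

**Lemma 2.3.1.** *Let $O$ be a rank one valuation ring over $k$, with algebraically closed fraction field $L$ and residue field $\kappa$. Let $\operatorname{Spec}O\to X$ be a $k$-morphism. Let $a/b$, with $b>0$, be the largest slope of $\mathcal E$ at $L$, and let $s\in\mathcal E(W(L))$ satisfy $F^bs=p^as$. Then $s\in\mathcal E(W(O))$. If all slopes at $\kappa$ are smaller than $a/b$, then $s$ maps to $0$ in $\mathcal E(W(\kappa))$.*

*Proof.* Write $\mathcal E(W(O))$ as a direct summand of $W(O)[1/p]^N$, and extend $\Psi=p^aF^{-b}$ by zero on the complement. Write $\Psi^j=A_j\sigma^{-bj}$. By the Dieudonné–Manin classification, the powers of $\Psi$ are bounded over $W(L)$. By (2.1), there is a $c$ such that all $p^cA_j$ have entries in $W(O)$.

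We may assume $s\in W(L)^N$. Given $e$, choose $0\ne z\in O$ with $[z]s\in W(O)^N+p^eW(L)^N$. Since $\Psi s=s$,
$$[z^{1/p^{bj}}]\,p^cs=p^cA_j\sigma^{-bj}([z]s)\in W(O)^N+p^eW(L)^N$$
for all $j$. Letting $j\to\infty$, we see that the first $e$ digits of each coordinate of $p^cs$ lie in $O$. This proves the first assertion.

In the situation of the second assertion, the equation $F^bs=p^as$ has no nonzero solution over $\kappa$. ∎

## 3. Determinants of lattices

In this section we prove that a Newton flag forces $U$ to have many regular functions. We use two results of Bhatt–Scholze.

* The functor of finite projective $W(R)$-lattices in $W(R)[1/p]^N$, on perfect rings $R$, is a union of perfections of projective schemes [BS, Theorem 1.1].
* Let $S$ be a perfect qcqs scheme. A perfect complex over $W(\mathcal O_S)$ which is acyclic after inverting $p$ has a determinant line bundle on $S$. This determinant is additive, commutes with pullback, and extends the usual determinant of vector bundles on $S$ [BS, Theorem 5.7].

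### 3.1. Lattices

Let $Z$ be a variety over $X$.

**Definition 3.1.1.** A *lattice* $M$ in $\mathcal E$ on $Z$ is a compatible family of finite projective $W(R)$-submodules generating $\mathcal E(W(R))$. Here $\operatorname{Spec}R$ runs over the sufficiently small affine opens of the perfection $Z^{\mathrm{perf}}$.

Write $M_\eta$ for the resulting lattice over $W(k(Z)^{\mathrm{perf}})$. By (2.1),
$$M(R)=\mathcal E(W(R))\cap M_\eta.\tag{3.1}$$
Thus inclusions of lattices can be checked at the generic point.

**Lemma 3.1.2.** *Any lattice $M_\eta$ at the generic point extends to a lattice on some $Z'$, where $Z'\to Z$ is projective and birational. If $Z$ is a smooth curve, we can take $Z'=Z$.*

*Proof.* On each member of a finite affine cover of $Z$, write $\mathcal E(W(R))\oplus P=W(R)[1/p]^N$, and choose a generic lattice $P_\eta$ in $P$. Then $M_\eta\oplus P_\eta$ is a point of the perfection of a projective scheme $T$. After replacing $T$ by a Frobenius twist, this point is a rational map $Z\dashrightarrow T$.

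Let $Z'$ resolve these finitely many rational maps. We obtain local lattices in $W[1/p]^N$ on $Z'$. By (3.1) they are stable under the projectors onto $\mathcal E$, and their images glue. ∎

We have $\operatorname{Pic}(Z^{\mathrm{perf}})_{\mathbb Q}=\operatorname{Pic}(Z)_{\mathbb Q}$, and we write this group additively. For lattices $M,N$, choose a lattice $P$ contained in both and put
$$\Delta(M,N)=\det(N/P)-\det(M/P).$$
This is independent of $P$, and $\Delta(M,N)+\Delta(N,N')=\Delta(M,N')$. The image $FM$ is a lattice isomorphic to $\sigma^*M$. Hence
$$\Delta(FM,FN)=p\,\Delta(M,N),\qquad\Delta(pM,pN)=\Delta(M,N).$$

**Definition 3.1.3.** We put $\lambda(M)=\frac1{p-1}\Delta(FM,M)\in\operatorname{Pic}(Z)_{\mathbb Q}$.

This class commutes with pullback and is additive in direct sums. The formulas above give
$$\lambda(M)-\lambda(N)=\Delta(M,N),\qquad\lambda(FM)=p\,\lambda(M),\qquad\lambda(pM)=\lambda(M).\tag{3.2}$$

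### 3.2. Nefness

**Proposition 3.2.1.** *If $Z$ is projective, then $\lambda(M)$ is nef for every lattice $M$ on $Z$.*

*Proof.* We may assume that $Z$ is a smooth projective curve. Let $r$ be the rank of $\mathcal E$. Choose $c$ with $p^cM\subset FM\subset p^{-c}M$. Choose an ample line bundle $H$ such that $(M/p)\otimes H$ is globally generated on $Z^{\mathrm{perf}}$.

Fix $j\ge1$ and put $N=p^{-cj}F^{-j}M$. Then $p^{2cj}N\subset M\subset N$. Since $(\sigma^j)^*(N/p)\simeq M/p$, the bundle $(N/p)\otimes H^{1/p^j}$ is globally generated.

For $0\le i\le2cj$, let $M_i$ be the lattice extending $M_\eta+p^iN_\eta$. Thus $M_0=N$ and $M_{2cj}=M$. The quotient $Q_i=M_i/M_{i+1}$ is killed by $p$ and finitely presented, and it is torsion free by (3.1). The local rings of $Z^{\mathrm{perf}}$ are valuation rings, so $Q_i$ is a vector bundle.

Multiplication by $p^i$ gives a generically surjective map $N/p\to Q_i$. Therefore $\det(Q_i\otimes H^{1/p^j})$ has a nonzero section, and $\deg Q_i\ge-rp^{-j}\deg H$. By (3.2),
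$$(1-p^{-j})\deg\lambda(M)=\deg\Delta(M,N)=\sum_i\deg Q_i\ge-2cjr\,p^{-j}\deg H .$$
Letting $j\to\infty$ gives $\deg\lambda(M)\ge0$. ∎

### 3.3. Bigness

**Proposition 3.3.1.** *Let $Z_m\supset\dots\supset Z_0$ be a Newton flag and $Z'\to Z_m$ an alteration. For $1\le r\le\operatorname{rank}\mathcal E$, let $M_r$ be any lattice in $\bigwedge^r\mathcal E$ on $Z'$. Then the nef class $\lambda=\sum_r\lambda(M_r)$ satisfies $\lambda^m>0$.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. We are free to replace $Z'$ by an alteration.

Choose $r$ such that the largest generic slope $a/b$ of $\bigwedge^r\mathcal E$ on $Z_m$ exceeds all of its generic slopes on $Z_{m-1}$. Let $L$ be an algebraic closure of $k(Z')$. By Dieudonné–Manin, there is a vector $s\in M_{r,\eta}\otimes W(L)$, not divisible by $p$, with $F^bs=p^as$. After an alteration, we may assume that $Z'$ is normal, that $M_r/p$ comes from a vector bundle on $Z'$, and that the reduction $\bar s$ is a rational section of this bundle.

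Choose a prime divisor $\Gamma_0\subset Z'$ mapping onto $Z_{m-1}$. Apply Lemma 2.3.1 and (2.1) to the valuations of $L$ lying over the prime divisors of $Z'$. We find that $\bar s$ is regular and vanishes along $\Gamma_0$.

Blow up the zero scheme of $\bar s$, and replace $\Gamma_0$ by its strict transform. Then $\bar s$ defines a subbundle $\mathcal O(\Gamma)\subset M_r/p$, where $\Gamma$ is an effective Cartier divisor containing $\Gamma_0$. Put
$$M_r^+=\{x\in p^{-1}M_r\mid px\bmod pM_r\in\mathcal O(\Gamma)\}.$$
This is a lattice, as one sees by lifting a local splitting of the subbundle. Since $M_r^+/M_r\simeq\mathcal O(\Gamma)$, formula (3.2) gives $\lambda(M_r)=\lambda(M_r^+)+\Gamma$. Thus $\lambda-\Gamma$ is nef by Proposition 3.2.1, and
$$\lambda^m\ge\lambda^{m-1}\cdot\Gamma\ge\lambda^{m-1}\cdot\Gamma_0 .$$
The last number is positive by induction, because $\Gamma_0\to Z_{m-1}$ is an alteration. ∎

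**Theorem 3.3.2.** *If $X$ has a Newton flag, then $\mathcal O(U)$ contains $n$ algebraically independent functions.*

*Proof.* Let $\mathcal G=\bigwedge^r\mathcal E$. Let $\mathcal G_i$ be the quotients of its slope filtration on $U$, with slopes $a_i/b$.

The filtration splits uniquely over $U^{\mathrm{perf}}$. Indeed, on a small affine open $\operatorname{Spec}R$, the obstruction and the ambiguity at each step lie in the cokernel and the kernel of $F-1$ on $\mathcal H(W(R))$, for an $F$-isocrystal $\mathcal H$ with negative slopes. The operator $F^{-1}$ is topologically nilpotent at the generic point, hence on $\mathcal H(W(R))$ by (2.1). So $F-1$ is bijective.

Choose generic lattices $N_{i,\eta}$ in $\mathcal G_i$ with $F^bN_{i,\eta}=p^{a_i}N_{i,\eta}$. By Lemma 3.1.2, their direct sum extends to a lattice $M_r$ on a projective birational model $X'\to X$. We use the same $X'$ for all $r$.

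Let $U'$ be the preimage of $U$. By (3.1), we have $M_r|_{U'}=\bigoplus N_i$ with $F^bN_i=p^{a_i}N_i$. Now (3.2) gives $p^b\lambda(N_i)=\lambda(N_i)$, so $\lambda(M_r)|_{U'}=0$.

The class $\lambda=\sum_r\lambda(M_r)$ is nef and $\lambda^n>0$, so it is big. A positive multiple is represented by a big line bundle which is trivial on $U'$. Its powers have sections which give $n$ algebraically independent functions on $U'$. Finally $\mathcal O(U')=\mathcal O(U)$, because $U$ is normal. ∎

## 4. Initial forms of horizontal sections

In this section we construct symmetric differentials which vanish where the Newton polygon jumps. Fix an algebraic closure $\overline K$ of $K$, and put
$$S=\operatorname{Sym}(\Omega^1_{K/k})\otimes_K\overline K .$$

### 4.1. The generic disc

Let $\mathcal C$ be a Cohen ring of $K$ over $W$. Let $\mathfrak S$ be the completion of $\mathcal C\otimes_WW(\overline K)$ along the kernel of its map to $\overline K$.

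For any chart, the inclusion $A\subset K$ lifts to a map $\widetilde A\to\mathcal C$. This identifies $\mathfrak S$ with $W(\overline K)[[\tau]]$, where $\tau_i=t_i-[\bar t_i]$. The composite $\widetilde A\to\mathfrak S$ is $\theta_x$ for the inclusion $x\colon A\to\overline K$.

For $0<\rho<1$ and $f=\sum a_J\tau^J\in\mathcal R:=\mathcal R_{\overline K}$, put
$$v_\rho(f)=\min_J\bigl(v_p(a_J)+\rho|J|\bigr).$$
The ring $\mathcal R$ is the completion of $\mathfrak S[1/p]$ for these valuations.

Suppose that $\rho$ is irrational and $f\ne0$. Then $v_\rho(f)=e+\rho m$ for unique integers $e$ and $m$. We define the *initial form*
$$\operatorname{in}_\rho(f)=\sum_{|J|=m}\overline{p^{-e}a_J}\;(d\bar t\,)^J\in S .$$
It is nonzero, homogeneous, and multiplicative in $f$. A unit $g\in\mathcal C^\times$ has $v_\rho(g)=0$ and $\operatorname{in}_\rho(g)=\bar g$.

**Lemma 4.1.1.**

1. *The ring $\mathcal R$, the maps $v_\rho$ and $\operatorname{in}_\rho$, and the sections $y(s)\in\mathcal E(\mathcal C)\otimes\mathcal R$ for $s\in\mathcal E(W(\overline K))$ are independent of the chart and of its map to $\mathcal C$.*
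2. *We have $v_{\rho/p}(\phi f)=v_\rho(f)$ and $\operatorname{in}_{\rho/p}(\phi f)=\operatorname{in}_\rho(f)^p$.*

*Proof.* (1) The coordinates of a second chart have the form
$$\tau_i'=c_i+\sum_ju_{ij}\tau_j+(\text{higher terms}),$$
with coefficients in $W(\overline K)$. Here $p\mid c_i$, and $(\bar u_{ij})$ is the Jacobian matrix. Since $\rho<1$, we get $v_\rho(\tau_i')=\rho$ and $\operatorname{in}_\rho(\tau'_i)=d\bar t'_i$. These forms are algebraically independent, which gives the assertions on $v_\rho$, $\operatorname{in}_\rho$ and $\mathcal R$.

The connection on $\mathcal E(\mathfrak S)$ is intrinsic. The points $\tau=0$ and $\tau'=0$ are congruent modulo $p$, and the crystal identifies the fibers at these points by the Taylor isomorphism. So a horizontal section has the same value in $\mathcal E(W(\overline K))$ at both points.

(2) This follows from $v_{\rho/p}(\phi(\tau_i)-\tau_i^p)\ge1>\rho$. ∎

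### 4.2. An estimate along a divisor

Let $w$ be an extension to $\overline K$ of the valuation of a prime divisor of $X$. Let $O$ be its valuation ring and $\kappa$ its residue field. Fix a chart containing the generic point of the divisor. We extend $w$ to $S$ by taking the minimum over the coefficients of the monomials $(d\bar t\,)^J$.

**Proposition 4.2.1.** *Let $a/b$ be the largest generic slope of $\mathcal E$, and let $s\in\mathcal E(W(\overline K))$ satisfy $F^bs=p^as$. Let $\xi\in\mathcal E(\widetilde A)^\vee$, and assume that $f=\xi(y(s))$ is nonzero.*

1. *We have $w(\operatorname{in}_\rho f)\ge0$ for all irrational $\rho\in(0,1)$.*
2. *If all slopes at $\kappa$ are smaller than $a/b$, then $w(\operatorname{in}_\rho f)\to\infty$ as $\rho\to0$.*

*Proof.* By Lemma 2.3.1 we have $s\in\mathcal E(W(O))$, so $f\in\mathcal R_O$. Part (1) follows from (2.1). For (2), we may replace $O$ by its completion.

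*Step 1.* For $\varepsilon>0$, consider the Gauss valuation on $W(O)[1/p]$ given by
$$u_\varepsilon\Bigl(\sum[x_i]p^i\Bigr)=\min_i\bigl(i+\varepsilon w(x_i)\bigr);$$
see [FF, Section 1.4]. It satisfies $u_\varepsilon\ge v_p$ and $u_\varepsilon\circ\sigma=u_{p\varepsilon}$. Let $B$ be the completion for all $u_\varepsilon$. Then $\sigma$ extends to an automorphism of $B$. For $z\in B$, the function $\varepsilon\mapsto u_\varepsilon(z)$ is concave. Hence it is everywhere finite if $z\neq0$.

Let $\mathcal R_B$ be the completion of $B[\tau]$ for all the valuations
$$v_{\rho,\varepsilon}\Bigl(\sum b_J\tau^J\Bigr)=\min_J\bigl(u_\varepsilon(b_J)+\rho|J|\bigr).$$
It contains $\mathcal R_O$, and $\phi$ and the derivations $\partial/\partial\tau_i$ extend to it by continuity. By looking at the leading digits of the coefficients of $f$, we obtain
$$v_\rho(f)\le v_{\rho,\varepsilon}(f)\le v_\rho(f)+\varepsilon\,w(\operatorname{in}_\rho f).\tag{4.1}$$

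*Step 2.* Choose a section $\kappa\to O$ over $k$, by lifting a transcendence basis and taking an algebraic closure. Besides $x\colon A\to O$, we have its reduction $x_0\colon A\to\kappa\subset O$. Put
$$c_i=[x(t_i)]-[x_0(t_i)],\qquad\tau_i'=\tau_i+c_i .$$
There is a $w_0>0$ such that $u_\varepsilon(c_i)\ge\min(1,\varepsilon w_0)$ for all $i$ and $\varepsilon$. Thus the elements of $\mathcal R_B$ can also be expanded in $\tau'$. When $\rho\le\min(1,\varepsilon w_0)$, the valuation $v_{\rho,\varepsilon}$ is given by the same formula in either expansion.

In particular $\mathcal R_\kappa$, with variables $\tau'$, maps $\phi$-equivariantly to $\mathcal R_B$. This map carries $\theta_{x_0}$ to $\theta_x$. Indeed, both resulting maps take values in the local ring $W(O)[[\tau]]$, and they agree on the étale coordinates and modulo the maximal ideal.

Put $L_0=W(\kappa)[1/p]$ and $V_0=\mathcal E(W(\kappa))$. The horizontal sections at $x_0$ give a horizontal, $F$-equivariant isomorphism
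$$V_0\otimes_{L_0}\mathcal R_B\simeq\mathcal E(\widetilde A)\otimes\mathcal R_B .$$
As $y(s)$ is horizontal, it corresponds to an element $\tilde s\in V_0\otimes_{L_0}B$, and $F^b\tilde s=p^a\tilde s$.

*Step 3.* The smallest subspace $V_1\subset V_0$ with $\tilde s\in V_1\otimes B$ is stable under $F^b$. After replacing $(a,b)$ by a multiple, $V_1$ has a basis $e_i$ with $F^be_i=p^{a-\delta_i}e_i$. The hypothesis on slopes says that the integers $\delta_i$ are positive.

Write $\tilde s=\sum e_i\otimes s_i$. The $s_i$ are linearly independent over $L_0$, and $\sigma^b(s_i)=p^{\delta_i}s_i$. All coefficients of the $\tau'$-expansion of $f$ lie in their $L_0$-span.

Put $q=p^b$ and fix $\varepsilon\ge1/w_0$. Any two norms on a finite dimensional $L_0$-space are equivalent. So for $z=\sum z_is_i\ne0$ with $z_i\in L_0$, and for $j\ge0$, we have
$$u_{\varepsilon/q^j}(z)=u_\varepsilon\Bigl(\sum_i\sigma^{-bj}(z_i)\,p^{-j\delta_i}s_i\Bigr)=\min_i\bigl(v_p(z_i)-j\delta_i\bigr)+O(1),$$
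with an error bounded independently of $z$ and $j$. Comparing with the case $j=0$, we find a constant $C$ such that $u_{\varepsilon/q^j}(z)\le u_\varepsilon(z)-j+C$.

If $\rho\le q^{-j}$, both $v_{\rho,\varepsilon}$ and $v_{\rho,\varepsilon/q^j}$ can be computed from the $\tau'$-expansion. Together with (4.1), this gives
$$v_\rho(f)\le v_{\rho,\varepsilon/q^j}(f)\le v_{\rho,\varepsilon}(f)-j+C\le v_\rho(f)+\varepsilon\,w(\operatorname{in}_\rho f)-j+C .$$
Hence $w(\operatorname{in}_\rho f)\ge(j-C)/\varepsilon$, which proves (2). ∎

### 4.3. Symmetric differentials

**Theorem 4.3.1.** *Let $D\subset X\setminus U$ be a prime divisor. Then $H^0(X,\operatorname{Sym}^m\Omega^1_X(-D))\ne0$ for some $m>0$.*

*Proof.* After replacing $\mathcal E$ by an exterior power, its largest generic slope exceeds all slopes at the generic point of $D$. Write the generic slopes as $a_1/b<\dots<a_h/b$ with integers $a_i$. Put
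$$a=a_h,\qquad d_i=a-a_i,\qquad q=p^b .$$
Choose $0\ne s\in\mathcal E(W(\overline K))$ with $F^bs=p^as$, and put $y=y(s)$. We fix one chart and use its Frobenius lift on $\mathcal C$ and $\mathcal R$. Then $F^by=p^ay$.

*Step 1.* Let $V_i$ be the quotient of slope $a_i/b$ in the slope filtration of $\mathcal E(\mathcal C)$. On $V_i$, the map $\Phi_i=p^{-a_i}F^b$ is power bounded and has unit determinant. So there is a $\mathcal C$-lattice $N_i\subset V_i$ which is generated by $\Phi_i(N_i)$.

We extend $v_\rho$ to $V_i\otimes\mathcal R$ by taking the minimum over the coordinates in a basis of $N_i$. The initial form of a nonzero vector lies in $(N_i/p)\otimes_KS$. Its coordinates are the initial forms of the coordinates attaining the minimum, and zero for the others. By Lemma 4.1.1,
$$v_{\rho/q}(\Phi_iz)=v_\rho(z),\qquad\operatorname{in}_{\rho/q}(\Phi_iz)=\overline\Phi_i(\operatorname{in}_\rho z),$$
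where $\overline\Phi_i$ is extended by the $q$-th power map of $S$.

Choose a linear splitting $\mathcal E(\mathcal C)=\bigoplus V_i$ of the slope filtration. Put $N=\bigoplus N_i$, write $y=\sum y_i$, and put $v_\rho(y)=\min_iv_\rho(y_i)$. The equation $F^by=p^ay$ becomes
$$y_i=p^{-d_i}\Phi_i(y_i)+\sum_{l>i}\Phi_{il}(y_l),\tag{4.2}$$
for some $\phi^b$-semilinear maps $\Phi_{il}\colon V_l\to V_i$. We have $y_h\ne0$, since $s$ has slope $a_h/b$.

*Step 2.* Fix an irrational $\rho_0\in(0,1)$. Put $\rho_j=\rho_0/q^j$ and $\beta_j(i)=v_{\rho_j}(y_i)$. Call $i$ *exact* if $y_i\ne0$ and, for all large $j$,
$$\beta_{j+1}(i)=\beta_j(i)-d_i,\qquad\operatorname{in}_{\rho_{j+1}}(y_i)=\overline\Phi_i(\operatorname{in}_{\rho_j}y_i).$$
We claim that for each $i$ there is an exact index $i'\ge i$ with
$$\min_{l\ge i}\beta_j(l)=-jd_{i'}+O(1).\tag{4.3}$$

For $i=h$, this follows from (4.2), with $i'=h$. Suppose that $i'$ works for $i+1$. Then there is a $C'$ such that, for every $j$, the last sum in (4.2) has $v_{\rho_{j+1}}$-valuation at least $-jd_{i'}-C'$. Consider the inequality
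$$\beta_j(i)-d_i<-jd_{i'}-C'.\tag{4.4}$$
If (4.4) never holds, then $i'$ also works for $i$.

If (4.4) holds for some $j$, then the first term on the right of (4.2) strictly dominates at $\rho_{j+1}$. Hence the two identities in the definition of exactness hold for this $j$. As $d_i>d_{i'}$, the inequality (4.4) then holds for $j+1$, and so for all larger indices. Thus $i$ is exact and satisfies (4.3) in place of $i'$. This proves the claim.

Applying the claim to the index $1$, we obtain an exact index $i$ and a constant $C$ such that
$$v_{\rho_j}(y_i)\le v_{\rho_j}(y)+C\quad\text{for all }j.\tag{4.5}$$
After replacing $\rho_0$ by some $\rho_j$, the exactness identities hold for all $j\ge0$.

By Lang's theorem, $(N_i/p)\otimes_K\overline K$ has a basis fixed by $\overline\Phi_i$. Let $\omega\in S$ be a nonzero coordinate of $\operatorname{in}_{\rho_0}(y_i)$ in this basis. It is homogeneous, and the same coordinate of $\operatorname{in}_{\rho_j}(y_i)$ is $\omega^{q^j}$.

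Let $\xi_\nu\in N^\vee$ be the coordinate forms for a $\mathcal C$-basis of $N_i$. Then there are $\gamma_\nu\in\overline K$, independent of $j$, such that
$$\omega^{q^j}=\sum_{\nu\in I_j}\gamma_\nu\operatorname{in}_{\rho_j}(\xi_\nu(y)),\qquad I_j=\{\nu\mid v_{\rho_j}(\xi_\nu(y))=v_{\rho_j}(y_i)\}.\tag{4.6}$$

*Step 3.* Let $w$ and $\widetilde A$ be as in Section 4.2, for any prime divisor of $X$. By Lemma 4.1.1, we may compute initial forms in this chart.

The localization $\widetilde A_{(p)}$ is dense in $\mathcal C$. Fix an integer $e>C$. Choose $g\in\widetilde A\setminus p\widetilde A$ and $\xi'_\nu\in\mathcal E(\widetilde A)^\vee$ with $g\xi_\nu-\xi'_\nu\in p^eN^\vee$. By (4.5), for $\nu\in I_j$ we have
$$\bar g\operatorname{in}_{\rho_j}(\xi_\nu(y))=\operatorname{in}_{\rho_j}(\xi'_\nu(y)).$$
Now (4.6) gives a constant $C_w$, independent of $j$, such that
$$q^jw(\omega)\ge\min_{\nu\in I_j}w\bigl(\operatorname{in}_{\rho_j}(\xi'_\nu(y))\bigr)-C_w .$$
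By Proposition 4.2.1 (1), the right side is bounded below, so $w(\omega)\ge0$. If $w$ lies over $D$, the right side tends to infinity by Proposition 4.2.1 (2), so $w(\omega)>0$.

*Step 4.* The coefficients of $\omega$ lie in a finite normal extension $K'/K$. Its norm is the product of its $\operatorname{Aut}(K'/K)$-conjugates, raised to the inseparable degree. This is a nonzero element of $\operatorname{Sym}^m\Omega^1_{K/k}$ for some $m$.

Step 3 applies to every extension of every divisorial valuation of a prime divisor of $X$. So the norm is regular in codimension one and vanishes along $D$. It is therefore a section of $\operatorname{Sym}^m\Omega^1_X(-D)$. We have $m>0$ because $H^0(X,\mathcal O_X(-D))=0$. ∎

## 5. Bigness of the cotangent bundle

### 5.1. Proof of Theorem 1.2.1

**Proposition 5.1.1.** *If $\mathcal O(U)$ contains $n$ algebraically independent functions, then $\Omega^1_X$ is big. In particular, $\Omega^1_X$ is big if $X$ has a Newton flag.*

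*Proof.* Let $D$ be the sum of the prime divisors contained in $X\setminus U$. The given functions lie in $H^0(X,\mathcal O(eD))$ for some $e$. Their monomials give $h^0(X,\mathcal O(jeD))\ge\binom{j+n}{n}$, so $D$ is big. Choose $c>0$ and an ample divisor $H$ such that $cD-H$ is linearly equivalent to an effective divisor.

Multiplying the sections given by Theorem 4.3.1, we get a nonzero section of $\operatorname{Sym}^m\Omega^1_X(-D)$ for some $m$. Its $c$-th power gives a nonzero section of $\operatorname{Sym}^{cm}\Omega^1_X(-H)$.

Let $\zeta$ be the class of $\mathcal O(1)$ on $\pi\colon\mathbb P(\Omega^1_X)\to X$. Then $cm\zeta-\pi^*H$ is effective, and $\zeta+e'\pi^*H$ is ample for large $e'$. Hence $(1+e'cm)\zeta$ is the sum of an ample class and an effective class, so $\zeta$ is big.

The last assertion follows from Theorem 3.3.2. ∎

Theorem 1.2.1 follows from this proposition and Lemma 2.2.2 (1). ∎

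### 5.2. Proof of Theorem 1.1.1

We use the following theorem, which collects results of L. Lafforgue, Deligne, Abe and Kedlaya [Ke2, Theorem 0.1.1]. Let $\mathbb L$ be an irreducible lisse $\overline{\mathbb Q}_\ell$-sheaf with determinant of finite order on a smooth variety over a finite field. Then:

* The characteristic polynomials of Frobenius have coefficients in a single number field $E$.
* Their roots have all complex absolute values equal to $1$, and are units at all finite places not dividing $p$.
* For each place of $E$ above $p$, there is an irreducible overconvergent $F$-isocrystal with $\overline{\mathbb Q}_p$-coefficients having the same characteristic polynomials. It is called a *companion* of $\mathbb L$.

Every irreducible lisse sheaf has a twist, by a character of the Galois group of the base field, with determinant of finite order [Del, 1.3.4]. So we may assume that the sheaf $\mathbb L$ in Theorem 1.1.1 is a direct sum of sheaves as above.

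Take the companions of all summands at all places above $p$. Descend each one to a finite coefficient field and forget the coefficients. Let $\mathcal E$ be the pullback to $X$ of their direct sum.

The next lemma follows the method of Koshikawa [Kos].

**Lemma 5.2.1.** *Let $C$ be the normalization of a closed curve in $X$. If the Newton polygon of $\mathcal E$ is constant on $C$, then $\mathbb L$ has finite monodromy on $C$.*

*Proof.* Descend $C\to X$ to a morphism $C_0\to X_0$, after enlarging the finite field. The sheaf $\mathbb L|_{C_0}$ is pure, so $\mathbb L|_C$ is semisimple [Del, 3.4.1]. It therefore suffices to treat an irreducible constituent $\mathbb L'$ of $\mathbb L|_{C_0}$, twisted to have determinant of finite order.

Fix a $p$-adic valuation on $\overline{\mathbb Q}$. The resulting Newton polygon of $\mathbb L|_{C_0}$ is constant. The polygon of each constituent is semicontinuous, by the existence of companions, and hence is also constant.

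Since $C_0$ is proper, convergent and overconvergent $F$-isocrystals on it coincide. By the slope filtration, the irreducible companion of $\mathbb L'$ is isoclinic. Its slope is $0$, as its determinant has finite order.

So the Frobenius eigenvalues of $\mathbb L'$ are units at all finite places and have all complex absolute values $1$. By Kronecker's theorem they are roots of unity. They have bounded degree over $\mathbb Q$, so their orders divide a fixed integer $N$.

By Chebotarev's theorem, $g^N$ is unipotent for every $g$ in the Zariski closure of the monodromy group of $\mathbb L'$. This group is reductive and contains no nontrivial torus, so it is finite. ∎

As $\mathbb L$ is large, the Newton polygon of $\mathcal E$ is nonconstant on every closed curve in $X$. By Lemma 2.2.2 (2) and (3), the variety $Y$ has a Newton flag. Proposition 5.1.1 completes the proof. ∎

### 5.3. Proof of Theorem 1.1.2

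Let $\mathcal A\to X$ be the abelian scheme. Let $\mathcal E$ be its Dieudonné isocrystal, with open Newton stratum $U$.

By Oort–Zink [OZ, Theorem 2.1], a $p$-divisible group with constant Newton polygon over a normal noetherian integral scheme of characteristic $p$ is isogenous to a completely slope divisible one. Thus there is an isogeny $\mathcal A_U\to\mathcal A'$ such that $\mathcal A'[p^\infty]$ has a filtration whose quotients $G_i$ are $p$-divisible groups with $G_i\simeq G_i^{(p^b)}$, for some $b>0$.

The determinant of the Lie algebra of $G_i$ is then isomorphic to its own $p^b$-th power, so it is torsion. The same holds for the dual of $G_i$. Hence the Hodge line bundle of
$$\mathcal B=(\mathcal A'\times\mathcal A'^\vee)^4$$
is torsion on $U$.

By Zarhin's trick, the generic fiber of $\mathcal B$ has a principal polarization. It extends over the normal scheme $U$ [FC, I.2.7]. Let $\psi$ be the resulting morphism from $U$ to the coarse moduli space of principally polarized abelian varieties.

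We claim that $\psi$ is generically finite onto its image. Otherwise, some curve in $U_{\overline K}$ through the geometric generic point of $U$ is contracted by $\psi$. After adding a level structure, $\mathcal B$ is constant along this curve. The rational Tate module of $\mathcal A_U$ is a direct summand of that of $\mathcal B$, so it has finite monodromy along the curve. This contradicts generic largeness.

A power of the Hodge line bundle descends to an ample line bundle on the coarse moduli space [FC, V.2.3]. Its pullback to $U$ is torsion. Sections of a suitable power therefore give $\dim X$ algebraically independent regular functions on $U$. The theorem follows from Proposition 5.1.1. ∎
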